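\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{times}

\def\RR{{\mathbb R}}
\def\eps{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Boundary regularity for the special Lagrangian equation with arbitrary phase}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Dirichlet problem for the special Lagrangian equation on a smooth uniformly convex domain with smooth boundary data. For subcritical phases the equation is neither concave nor uniformly elliptic, and its viscosity solution can be singular in the interior. We prove that, in every dimension and for every phase, the solution is smooth in a neighbourhood of the boundary and satisfies an \emph{a priori} estimate there. An example shows that uniform convexity cannot be weakened to strict convexity.
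\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Omega\subset\RR^n$, $n\geq 2$, be a bounded domain with smooth boundary. The phase of a real symmetric matrix $M$, of any size, with eigenvalues $\lambda_i$ is
\[
F(M):=\sum_i\arctan\lambda_i .
\]
By Harvey and Lawson \cite{HL82}, the gradient graph of a smooth function $u$ is a special Lagrangian submanifold of $\mathbb C^n$ exactly when $F(D^2u)$ is constant. Given $\Theta\in(-\frac{n\pi}2,\frac{n\pi}2)$ and a function $\varphi$, we are concerned with the problem
\begin{equation}\label{eqn}
\left\{
\begin{aligned}
F(D^2u)&=\Theta &&\text{in }\Omega,\\
u&=\varphi &&\text{on }\partial\Omega.
\end{aligned}
\right.
\end{equation}
Suppose that $\Omega$ is uniformly convex, that is, all principal curvatures of $\partial\Omega$ are positive. Then \eqref{eqn} has a unique viscosity solution $u\in C^0(\bar\Omega)$, by Harvey and Lawson \cite{HL09}. Nirenberg asked when the weak solutions of \cite{HL09} are smooth; see Pidaparthy and Rubinstein \cite{PR} for an account of this problem.

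For \eqref{eqn} the answer depends on the phase. If $|\Theta|\geq\frac{(n-2)\pi}2$, the level set $\{F=\Theta\}$ is convex, as shown by Yuan \cite{Yuan}, and smooth data give $u\in C^\infty(\bar\Omega)$; see Caffarelli, Nirenberg and Spruck \cite{CNS}, Collins, Picard and Wu \cite{CPW}, Lu \cite{Lu} and \cite{PR}. In the \emph{subcritical} range $|\Theta|<\frac{(n-2)\pi}2$ this convexity is lost, and so is interior regularity. Nadirashvili and Vl\u adu\c t \cite{NV} and Wang and Yuan \cite{WY} found singular $C^{1,\alpha}$ solutions, which occur even for analytic data on a ball. Mooney and Savin \cite{MS} found Lipschitz solutions which are not $C^1$ and whose gradient graphs are not minimal.

To our knowledge, it has remained open whether such singularities can reach the boundary when the data are smooth. Two theorems suggest that they cannot. Silvestre and Sirakov \cite{SS} proved that viscosity solutions of smooth uniformly elliptic equations are $C^{2,\alpha}$ near the boundary, without any concavity. Lawson and Osserman \cite{LO} obtained smoothness near the boundary for Lipschitz minimal graphs of any codimension over uniformly convex domains. Neither theorem applies to \eqref{eqn}: the ellipticity degenerates as $|D^2u|\to\infty$, and the graph of $Du$ need be neither Lipschitz nor minimal.

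We settle this question. Write $d(x)=\operatorname{dist}(x,\partial\Omega)$ and $\Omega_\delta=\{x\in\Omega:d(x)<\delta\}$.

\begin{theorem}\label{thm}
Let $\Omega\subset\RR^n$ be a bounded, smooth, uniformly convex domain, let $|\Theta|<\frac{n\pi}2$ and let $\varphi\in C^\infty(\bar\Omega)$. Then there is $\delta>0$ such that the viscosity solution $u$ of \eqref{eqn} belongs to $C^\infty(\overline{\Omega_\delta})$, and
\[
\|u\|_{C^{2,1/2}(\overline{\Omega_\delta})}\leq C.
\]
The constants $\delta$ and $C$ depend only on $\Omega$, $\Theta$ and an upper bound for $\|\varphi\|_{C^5(\bar\Omega)}$.
\end{theorem}

In particular, the singular set of $u$ is a compact subset of $\Omega$. The theorem is new for all subcritical phases, and by \cite{NV} it cannot be extended to all of $\Omega$.

Our starting point is the work of Dong, Li and Nguyen \cite{DLN} on the fully nonlinear Yamabe equation, in which a solution previously known to be only Lipschitz at the boundary is shown to be smooth there. Their central step \cite[Lemmas 3.6 and 3.8]{DLN}, which develops ideas of \cite{CNS} and Trudinger \cite{Trudinger}, keeps the tangential part of the Hessian a definite distance away from the set where the equation can no longer be solved for the double normal derivative. For \eqref{eqn}, the equation can be solved for that derivative exactly when the tangential Hessian $M'$ lies in the window
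\begin{equation}\label{window}
|F(M')-\Theta|<\frac\pi2 .
\end{equation}
For subcritical phases this set has two sides and is not convex, so the supporting hyperplanes used in \cite{DLN} are not available. Instead we use the fact that, on a uniformly convex domain, each side corresponds to a smooth critical value of the normal derivative. A barrier keeps $u$ away from both values (Lemma \ref{key}). This gives the first half of the proof.

\begin{proposition}\label{prop}
Let $\Omega$ and $\Theta$ be as in Theorem \ref{thm} and let $\varphi\in C^4(\bar\Omega)$. Then $u$ is Lipschitz in $\bar\Omega$ and differentiable at each boundary point, $Du|_{\partial\Omega}$ is Lipschitz, and
\[
|u(x)-u(y)-Du(y)\cdot(x-y)|\leq C|x-y|^2\quad\text{for }x\in\bar\Omega,\ y\in\partial\Omega .
\]
The Lipschitz constants and $C$ depend only on $\Omega$, $\Theta$ and an upper bound for $\|\varphi\|_{C^4(\bar\Omega)}$.
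\end{proposition}

For a concave equation, the maximum principle would carry such a bound into the interior. Here it does not, and the main difficulty is to gain regularity while the equation may degenerate arbitrarily close to $\partial\Omega$. The new ingredient is a strong maximum principle along lines (Lemma \ref{line}). For a smooth solution, the linearized coefficients satisfy
\[
(I+(D^2u)^2)^{-1}\geq\frac{e\otimes e}{1+|Du_e|^2}
\]
for each unit vector $e$. So the equation for $u_e$ is nondegenerate in the direction $e$ wherever $u_e$ is touched by an affine function, however large the rest of the Hessian is. We prove a version of this fact for viscosity solutions. Together with \eqref{window} and Savin's small perturbation theorem \cite{Savin}, it shows that $u$ is regular wherever its normal derivative is nearly affine along $\partial\Omega$. A second use of the same principle shows that no other boundary points exist.

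The assumption on the curvatures cannot be dropped, even at one point.

\begin{example}\label{Ex1}
Let $-\frac{n\pi}2<\Theta<\frac{(n-2)\pi}2$, and let
\[
\Omega=\{(x',x_n)\in\RR^n:|x'|^4+(x_n-1)^2<1\},
\]
which is smooth and strictly convex. There is a quadratic polynomial $\varphi$ for which the viscosity solution $u\in C^0(\bar\Omega)$ of \eqref{eqn} satisfies
\[
u(0,t)-u(0,0)\geq\tfrac38\sqrt t\quad\text{for }0<t\leq\tfrac14 .
\]
\end{example}

We leave two related questions open.

\begin{question}
For subcritical phases, the domains on which \eqref{eqn} is solved in \cite{HL09} include non-convex ones. For which of them does Theorem \ref{thm} hold?
\end{question}

\begin{question}
Does Theorem \ref{thm} hold when $D^2u$ is replaced by the complex Hessian?
\end{question}

Section \ref{Sec2} collects facts about $F$ and its viscosity solutions, including the maximum principle along lines. Proposition \ref{prop} is proved in Section \ref{Sec3}, Theorem \ref{thm} in Section \ref{Sec4}, and Example \ref{Ex1} in Section \ref{Sec5}.

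\section{Notation and preliminary results}\label{Sec2}

\subsection{Some facts on $F$}

For symmetric matrices we write $M[\xi]=M\xi\cdot\xi$ and $A\cdot M=\operatorname{tr}(AM)$. Since $DF(M)=(I+M^2)^{-1}$,
\begin{equation}\label{F1}
0\leq F(M+N)-F(M)\leq\operatorname{tr}N\quad\text{for }N\geq0 .
\end{equation}
Given a unit vector $\nu$, let $M'$ be the restriction of the form $M$ to $\nu^\perp$. The function $R\mapsto F(M+R\,\nu\otimes\nu)$ is strictly increasing, and by \cite[Lemma 1.2]{CNS}
\begin{equation}\label{F2}
F(M+R\,\nu\otimes\nu)\to F(M')\pm\frac\pi2\quad\text{as }R\to\pm\infty,
\end{equation}
uniformly for $M$ in bounded sets. By compactness, for each $K$ there is $c_K>0$ such that
\begin{equation}\label{F3}
|F(M)-F(M')|\leq\frac\pi2-c_K\quad\text{if }|M|\leq K .
\end{equation}

The next lemma expresses the nondegeneracy in a single direction. No bound on $X$ or $Y$ is assumed.

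\begin{lemma}\label{matrix}
Let $e$ be a unit vector and $N$ a symmetric matrix with $|Ne|\leq\Lambda$. Let $c\in\RR^n$ and $0<\kappa\leq1$ satisfy $\kappa|c|^2\leq1$. If $X,Y$ are symmetric and
\begin{equation}\label{XY}
X[\xi+\rho e]-Y[\xi]\leq-\kappa(\rho-c\cdot\xi)^2\quad\text{for all }\xi\in\RR^n,\ \rho\in\RR,
\end{equation}
then
\[
F(Y+N)-F(X+N)\geq\frac{\kappa}{4(1+\Lambda^2)} .
\]
\end{lemma}

\begin{proof}
Taking $\xi=0$ gives $X[e]\leq-\kappa$. Put $b=Xe/X[e]$ and $S=X-X[e]\,b\otimes b$. Then $b\cdot e=1$ and $Se=0$. For $\rho=-b\cdot\xi$ we have $X[\xi+\rho e]=S[\xi]$. With $M=S+N$, we therefore obtain $|Me|\leq\Lambda$ and
\begin{equation}\label{sandwich}
X+N\leq M-\kappa\,b\otimes b,\qquad Y+N\geq M+\kappa(b+c)\otimes(b+c).
\end{equation}

Define real numbers $\alpha,\beta$ by $b\cdot(I+iM)^{-1}b=\alpha-i\beta$. By the Cauchy--Schwarz inequality,
\[
\alpha=(I+M^2)^{-1}[b]\geq\frac{(b\cdot e)^2}{(I+M^2)[e]}\geq\frac1{1+\Lambda^2}.
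\]
Now $F(M)$ is a continuous branch of $\arg\det(I+iM)$, and
\[
\det(I+iM+it\,b\otimes b)=(1+t\beta+it\alpha)\det(I+iM).
\]
Hence, with the principal value of the argument,
\[
F(M+t\,b\otimes b)-F(M)=\arg(1+t\beta+it\alpha)\quad\text{for }t\in\RR .
\]

If $\kappa\beta\geq-2$, then \eqref{sandwich} gives $F(Y+N)\geq F(M)$ and
\[
F(M)-F(X+N)\geq\arg(1-\kappa\beta+i\kappa\alpha)\geq\arctan\frac{\kappa}{3(1+\Lambda^2)}\geq\frac{\kappa}{4(1+\Lambda^2)} .
\]
If $\kappa\beta<-2$, we use $(b+c)\otimes(b+c)\geq\frac12b\otimes b-c\otimes c$ and \eqref{F1} to get
\[
F(Y+N)\geq F\Big(M+\frac\kappa2\,b\otimes b\Big)-\kappa|c|^2\geq F(M)+\frac\pi2-1 .
\]
As $F(X+N)\leq F(M)$ and $\frac\pi2-1>\frac14$, the conclusion holds in this case too.
\end{proof}

\subsection{Some facts on viscosity solutions}

By a \emph{solution} we mean a continuous viscosity solution of $F(D^2v)=\Theta$, and similarly for subsolutions and supersolutions. A \emph{quadratic solution} is a solution which is a polynomial of degree at most two. Solutions are preserved by rigid motions, by adding affine functions, and by the rescaling $v\mapsto r^{-2}v(r\,\cdot)$. If $v$ is a solution, then $-v$ is a solution with phase $-\Theta$.

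We use the following two known results.

\begin{lemma}[{\cite[Section 6]{HL09}}]\label{comp}
Let $D$ be bounded and open, and let $v_1,v_2\in C^0(\bar D)$ be a subsolution and a supersolution in $D$. If $v_1\leq v_2$ on $\partial D$, then $v_1\leq v_2$ in $D$. In particular, an affine function which bounds the difference of two solutions on $\partial D$ also bounds it in $D$.
\end{lemma}

\begin{lemma}[{\cite[Theorem 1.1]{Savin}}, combined with Schauder estimates]\label{savin}
For each $K$ there are $\bar\eps,C>0$, depending only on $n$ and $K$, with the following property. If $v$ is a solution in $B_1$, $P$ is a quadratic solution with $|D^2P|\leq K$, and $\|v-P\|_{L^\infty(B_1)}\leq\bar\eps$, then $v$ is smooth in $B_{1/2}$ and
\[
\|v-P\|_{C^3(B_{1/2})}\leq C\|v-P\|_{L^\infty(B_1)} .
\]
\end{lemma}

We now prove the maximum principle along lines. The proof doubles variables in the manner of Ishii and Lions \cite{IL}, but only in one direction, and uses Hopf's exponential barrier.

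\begin{lemma}\label{line}
Given $T,\Lambda,\eta>0$, there is $\theta=\theta(n,T,\Lambda,\eta)>0$ with the following property. Let $e$ be a unit vector, $v$ a solution in a neighbourhood of $\bar B_1+[0,T]e$, and $q$ a quadratic polynomial with $|(D^2q)e|\leq\Lambda$. Suppose that $z=v-q$ satisfies
\[
z(x+te)\leq z(x)\quad\text{and}\quad z(x+Te)\leq z(x)-\eta\qquad\text{for }x\in\bar B_1,\ t\in[0,T].
\]
Then $z(te)\leq z(0)-\theta t$ for $t\in[0,T]$.
\end{lemma}

\begin{proof}
Let $\mu=16nT(1+\Lambda^2)$, and choose $\eps>0$ with
\[
\eps\exp(\mu T)\leq\eta,\qquad \eps\mu^2\exp(\mu T)\leq(1+4T^2)^{-1}.
\]
On $\bar B_1\times[0,T]$ define
\[
\chi(x,t)=\exp\big(\mu(t-T|x|^2)\big)-1,\qquad W(x,t)=z(x+te)-z(x)+\eps\chi(x,t).
\]
We have $\chi\leq0$ if $t=0$ or $|x|=1$, and $\eps\chi\leq\eta$ everywhere. So $W\leq0$ on the boundary of $B_1\times(0,T)$. It suffices to prove that $W\leq0$ everywhere, since $W(0,t)\leq0$ gives the conclusion with $\theta=\eps\mu$.

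Suppose that $\max W>0$. Let $\xi^\perp$ denote the component of $\xi$ orthogonal to $e$. For large $j$, maximize
\[
z(\tilde x)-z(x)+\eps\chi\big(x,e\cdot(\tilde x-x)\big)-j|(\tilde x-x)^\perp|^2
\]
over the set where $x\in\bar B_1$, $0\leq e\cdot(\tilde x-x)\leq T$, and $|(\tilde x-x)^\perp|$ is at most a small fixed number. As $j\to\infty$ the maximum points accumulate at maximum points of $W$. So they are interior for large $j$. Fix such a $j$ and a maximum point $(\tilde x,x)$, and put
\[
N=D^2q,\qquad c=2Tx,\qquad \kappa=\eps\mu^2\big(1+\chi(x,e\cdot(\tilde x-x))\big)>0 .
\]
Then $\kappa\leq1$ and $\kappa|c|^2\leq1$.

Apply the theorem on sums \cite[Theorem 3.2]{CIL}, and evaluate the resulting matrix inequality on the vectors $(\xi+\rho e,\xi)$. The Hessian of the penalty term vanishes on these vectors. For each $\delta>0$ we obtain symmetric matrices $X,Y$ with $F(X+N)\geq\Theta\geq F(Y+N)$ and
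\[
X[\xi+\rho e]-Y[\xi]\leq-\kappa(\rho-c\cdot\xi)^2+\frac{2T\kappa}\mu|\xi|^2+\delta\big(|\xi+\rho e|^2+|\xi|^2\big).
\]
Thus $X-\delta I$ and $Y+(\delta+2T\kappa/\mu)I$ satisfy \eqref{XY}. By Lemma \ref{matrix} and \eqref{F1},
\[
\frac{\kappa}{4(1+\Lambda^2)}\leq2n\delta+\frac{2nT\kappa}\mu=2n\delta+\frac{\kappa}{8(1+\Lambda^2)} .
\]
Since $\kappa$ does not depend on $\delta$, this is false for small $\delta$.
\end{proof}

\section{Boundary second derivative estimates}\label{Sec3}

From here until the last step of Section \ref{Sec4} we assume only that $\varphi\in C^4(\bar\Omega)$, and we extend $\varphi$ to $\RR^n$. Unless stated otherwise, constants depend only on $\Omega$, $\Theta$ and an upper bound for $\|\varphi\|_{C^4}$.

Let $\nu$ be the inner unit normal, and let $\Pi=-D^2d$ on $\partial\Omega$. Then $\Pi\nu=0$, and $\Pi\geq\kappa_0I$ on $\nu^\perp$ for some $\kappa_0>0$. For $x$ near $\partial\Omega$, let $\hat x$ be the nearest point of $\partial\Omega$. Fix $s_0>0$ such that $d$ is smooth on $\overline{\Omega_{s_0}}$ and $s_0|\Pi|\leq\frac12$. \emph{Adapted coordinates} at $y\in\partial\Omega$ are Euclidean coordinates $x=(x',x_n)$ with origin $y$ and $e_n=\nu(y)$. In such coordinates, uniform convexity gives
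\begin{equation}\label{convex}
|x|^2\leq Cx_n\quad\text{and}\quad d(x)\leq x_n\qquad\text{on }\bar\Omega .
\end{equation}
We set
\[
w=u-\varphi,\qquad G(y,s)=\frac{w(y+s\nu(y))}s\quad\text{for }y\in\partial\Omega,\ 0<s<s_0 .
\]

\subsection{Mixed normal-tangential estimate}

The following is the classical rotation argument of \cite{CNS}, carried out with differences.

\begin{lemma}\label{mixed}
The solution $u$ is Lipschitz in $\bar\Omega$, with constant at most $C$. At each point $x\in\Omega_{s_0}$ where $u$ is differentiable,
\begin{equation}\label{tang}
|Dw(x)\cdot e|\leq Cd(x)\quad\text{for all unit vectors }e\perp\nu(\hat x).
\end{equation}
Consequently, there is a constant $L$ such that
\begin{equation}\label{GLip}
|G|\leq L,\qquad |G(y,s)-G(\tilde y,s)|\leq L|y-\tilde y| .
\end{equation}
\end{lemma}

\begin{proof}
Use adapted coordinates at $y\in\partial\Omega$, and put $\tau=\tan(\Theta/n)$. The functions
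\[
\varphi(0)+D\varphi(0)\cdot x+\frac\tau2|x|^2\pm Cx_n
\]
are solutions, and by \eqref{convex} they bound $\varphi$ from above and below on $\partial\Omega$. Hence $|u(x)-u(y)|\leq C|x-y|$ for $x\in\bar\Omega$. Comparing $u(\cdot+\xi)$ with $u$ in $\Omega\cap(\Omega-\xi)$ gives the Lipschitz bound. In particular $|w|\leq Cd$.

For a unit vector $e\perp e_n$ and $\Pi=\Pi(y)$, consider the Killing field
\[
V(x)=e+(\Pi e\cdot x)e_n-x_n\Pi e ,
\]
and let $\mathcal R_t$ be its flow. On $\partial\Omega$ we have $\nu(x)=e_n-\Pi x+O(|x|^2)$, so $|V\cdot\nu|\leq C|x|^2$. Let $D_t=\Omega\cap\mathcal R_t^{-1}\Omega$ for small $t>0$. If $x\in\partial D_t$, then one of the points $x$, $\mathcal R_tx$ lies on $\partial\Omega$, and the other is within $Ct(|x|^2+t)$ of $\partial\Omega$. Therefore
\[
|w\circ\mathcal R_t-w|\leq Ct(|x|^2+t)\quad\text{on }\partial D_t .
\]
If $\ell$ is the first order Taylor polynomial of $V\cdot D\varphi$ at $0$, then also
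\[
|\varphi\circ\mathcal R_t-\varphi-t\ell|\leq Ct(|x|^2+t)\quad\text{on }\bar\Omega .
\]
By \eqref{convex}, it follows that $|u\circ\mathcal R_t-u-t\ell|\leq Ct(x_n+t)$ on $\partial D_t$. By Lemma \ref{comp} the same holds in $D_t$, and hence $|w\circ\mathcal R_t-w|\leq Ct(x_n+t)$ there.

If $u$ is differentiable at $se_n$, we divide by $t$ and let $t\to0$ to get
\[
|Dw(se_n)\cdot(e-s\Pi e)|\leq Cs .
\]
This proves \eqref{tang}. Since $e-s\Pi e$ is the derivative of $y\mapsto y+s\nu(y)$ in the direction $e$, the locally Lipschitz function $G$ satisfies $|\nabla_yG|\leq C$ almost everywhere. This gives \eqref{GLip}.
\end{proof}

\subsection{Double normal estimate}

If $w$ were smooth with normal derivative $m$ at $y\in\partial\Omega$, the tangential Hessian of $u$ at $y$ would be $(D^2\varphi(y)-m\Pi(y))'$. Accordingly we define
\[
\Phi(y,m)=F\big((D^2\varphi(y)-m\Pi(y))'\big).
\]
This is a $C^2$ function with $\partial_m\Phi<0$, and $\Phi(y,m)\to\mp\frac{(n-1)\pi}2$ as $m\to\pm\infty$. The next lemma plays the role of \cite[Lemmas 3.6 and 3.8]{DLN}.

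\begin{lemma}\label{key}
There are $c_0,s_1>0$ such that
\[
|\Phi(y,G(y,s))-\Theta|\leq\frac\pi2-c_0\quad\text{for }y\in\partial\Omega,\ 0<s\leq s_1 .
\]
\end{lemma}

\begin{proof}
By the symmetry $(u,\varphi,\Theta)\mapsto(-u,-\varphi,-\Theta)$, it suffices to prove that $\Phi(y,G)\geq\Theta-\frac\pi2+c_0$. If $\Theta-\frac\pi2\leq-\frac{(n-1)\pi}2$, this follows from $|G|\leq L$. Otherwise the equation
\[
\Phi(y,\gamma(y))=\Theta-\frac\pi2
\]
defines a function $\gamma$ with $\|\gamma\|_{C^2(\partial\Omega)}\leq C$. Extend $\gamma$ to be constant along normals, and for $\eta\in(0,1)$ put
\[
U=\varphi+(\gamma-\eta)d+Kd^2\quad\text{in }\Omega_{s_0}.
\]

At $x=y+s\nu(y)$ we restrict forms to $\nu(y)^\perp$. There $D^2d(x)=-\Pi(y)+O(s)$ and $(D^2d(x))'\leq-\kappa_0I$. Hence
\begin{align*}
(D^2U)'&=(D^2\varphi)'+(\gamma-\eta+2Ks)(D^2d)'+s(D^2\gamma)'\\
&\leq\big(D^2\varphi(y)-\gamma(y)\Pi(y)\big)'+(C_1s+C_1\eta-2K\kappa_0s)I,
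\end{align*}
with $C_1$ independent of $K$ and $\eta$. Fix $K\geq C_1/(2\kappa_0)$ so large that $U\geq u$ on $\{d=s_0\}$ for all $\eta\in(0,1)$. Now $D^2U$ is bounded independently of $\eta$. By \eqref{F3} and \eqref{F1}, there is $c>0$ independent of $\eta$ with
\[
F(D^2U)\leq F((D^2U)')+\frac\pi2-c\leq\Theta+nC_1\eta-c .
\]
So $U$ is a supersolution for a small fixed $\eta$, and $u\leq U$ in $\Omega_{s_0}$. Thus $G(y,s)\leq\gamma(y)-\eta/2$ for $s\leq\min\{s_0/2,\eta/(2K)\}$. The claim follows since $\partial_m\Phi<0$.
\end{proof}

\begin{lemma}\label{normal}
The limit $g(y)=\lim_{s\to0}G(y,s)$ exists for each $y\in\partial\Omega$. After enlarging $L$,
\begin{equation}\label{gest}
|g(y)-g(\tilde y)|\leq L|y-\tilde y|,\qquad |G(y,s)-g(y)|\leq Ls,
\end{equation}
and $|\Phi(y,g(y))-\Theta|\leq\frac\pi2-c_0$.
\end{lemma}

\begin{proof}
In view of \eqref{GLip} and Lemma \ref{key}, it suffices to show that $|G(y,s)-G(y,h)|\leq Kh$ whenever $0<s<h$ and $h$ is small. By symmetry we only prove the lower bound. Let $m=G(y,h)$. By Lemma \ref{key} and \eqref{F2}, there is $R\leq C$ with
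\[
F(M_0)\geq\Theta+\frac{c_0}2,\qquad\text{where }M_0=D^2\varphi(y)-m\Pi(y)+2R\,\nu(y)\otimes\nu(y).
\]
In $D=\{x\in\Omega_h:|\hat x-y|<\delta\}$ consider
\[
U=\varphi+(m-Kh)d+Rd^2-\delta|\hat x-y|^2,\qquad K=R+\frac{L^2}{4\delta}.
\]
We have $|D^2U-M_0|\leq C(\delta+h+Kh)$ in $D$. So we can fix $\delta$ small such that $U$ is a subsolution for all small $h$.

Clearly $U\leq u$ on $\partial D\cap\partial\Omega$. Where $d=h$, \eqref{GLip} gives
\[
w\geq mh-Lh|\hat x-y|\geq mh-\frac{L^2h^2}{4\delta}-\delta|\hat x-y|^2=U-\varphi .
\]
Where $|\hat x-y|=\delta$, we have $u-U\geq\delta^3-Ch\geq0$ for small $h$. Hence $U\leq u$ in $D$. On the normal through $y$ this gives $G(y,s)\geq m-Kh$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
By \eqref{gest}, for $x\in\Omega_{s_0}$,
\begin{equation}\label{expand}
|w(x)-g(\hat x)d(x)|\leq Ld(x)^2 .
\end{equation}
Hence $u=\varphi+g(y)d+O(|x-y|^2)$ near $y\in\partial\Omega$. Together with Lemma \ref{mixed}, this proves the proposition, with $Du=D\varphi+g\nu$ on $\partial\Omega$.
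\end{proof}

We shall also need the continuity of the gradient at the boundary.

\begin{corollary}\label{gradcont}
If $u$ is differentiable at $x\in\Omega_{s_0}$, then $|Du(x)-Du(\hat x)|\leq C\sqrt{d(x)}$.
\end{corollary}

\begin{proof}
Let $s=d(x)$, and use adapted coordinates at $\hat x$. Let $\xi$ be a unit vector and $t>0$. For $\tilde x$ on the boundary of $\Omega\cap(\Omega-t\xi)$, Proposition \ref{prop} and \eqref{convex} give
\[
|u(\tilde x+t\xi)-u(\tilde x)-tDu(0)\cdot\xi|\leq Ct(|\tilde x|+t)\leq Ct\Big(\sqrt s+\frac{\tilde x_n}{\sqrt s}+t\Big).
\]
By Lemma \ref{comp} the last bound also holds inside. Take $\tilde x=se_n$, divide by $t$ and let $t\to0$.
\end{proof}

\section{Smoothness near the boundary}\label{Sec4}

For $y\in\partial\Omega$ we define the \emph{regularity scale}
\[
\varrho(y)=\sup\big\{r\in(0,1]:u\in C^3(\Omega\cap B_r(y))\text{ and }|D^3u|\leq(rd)^{-1/2}\text{ there}\big\},
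\]
with $\varrho(y)=0$ if there is no such $r$. If $\varrho(y)>0$, then integrating the bound on $D^3u$ shows that $u$ is $C^{2,1/2}$ up to the boundary near $y$. Our goal is a positive lower bound for $\varrho$.

\subsection{Small perturbations at the boundary}

We need a boundary version of Lemma \ref{savin}. It follows from the interior one by a standard compactness argument, which we include.

\begin{lemma}\label{small}
For each $K$ there is $\eps_0>0$ with the following property. Let $y\in\partial\Omega$ and $0<r\leq\eps_0^2$. If $P$ is a quadratic solution with $|D^2P|\leq K$ and $|u-P|\leq\eps_0r^2$ in $\Omega\cap B_{2r}(y)$, then $\varrho(y)\geq r/4$.
\end{lemma}

\begin{proof}
In this proof constants may also depend on $K$. We first claim that there are $\lambda\in(0,\frac14)$ and $\eps_*,C>0$ such that the following holds. Suppose that $\eps\leq\eps_*$, $r\leq\eps^2$, and $P$ is a quadratic solution with
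\[
|D^2P|\leq K+1,\qquad |u-P|\leq\eps r^2\quad\text{in }\Omega\cap B_r(y).
\]
Then there is a quadratic solution $\tilde P$ with
\begin{equation}\label{improve}
|D^2\tilde P-D^2P|\leq C\eps,\qquad |u-\tilde P|\leq\eps\lambda^{5/2}r^2\quad\text{in }\Omega\cap B_{\lambda r}(y).
\end{equation}

Consider a sequence of such configurations with $\eps_k\to0$; the boundary data may vary with $k$. It suffices to prove \eqref{improve} along a subsequence, with $\lambda$ and $C$ depending only on $n$ and $K$. In adapted coordinates at $y_k$, put $\Omega^k=r_k^{-1}\Omega$ and
\[
\zeta_k(x)=\frac{(u_k-P_k)(r_kx)}{\eps_kr_k^2},\qquad x\in\Omega^k\cap B_1 .
\]
Then $|\zeta_k|\leq1$, and we may assume that $DF(D^2P_k)\to A>0$. By Lemma \ref{savin}, a subsequence of $\zeta_k$ converges in $C^2_{\rm loc}(B_1^+)$ to a solution $\zeta$ of $A\cdot D^2\zeta=0$.

Since $u_k$ is uniformly Lipschitz, $|DP_k(0)|\leq C$. So the restriction of $\varphi_k-P_k$ to $\partial\Omega$ is bounded in $C^3$. As $r_k/\eps_k\to0$, Taylor's theorem gives $\zeta_k=q_k(x')+o(1)$ on $\partial\Omega^k\cap B_1$, with quadratic polynomials $q_k$. These are bounded because $|\zeta_k|\leq1$, so we may assume that $q_k\to q$.

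For $|x_0'|\leq\frac12$ let
\[
\phi=C_1|x'-x_0'|^2+C_2x_n(1-x_n)\quad\text{in }D_k=\Omega^k\cap B_{1/4}((x_0',0)).
\]
Choose first $C_1$ and then $C_2\geq C_1$ so large that $|\zeta_k-q|\leq\phi+o(1)$ on $\partial D_k$ and $A\cdot D^2(\phi\pm q)\leq-1$. For large $k$, the functions $r_k^{-2}P_k(r_k\,\cdot)+\eps_k(q\pm\phi)$ are then a supersolution and a subsolution, respectively. By comparison,
\[
|\zeta_k-q|\leq C_2x_n+o(1)\quad\text{for }|x'|\leq\tfrac12,\ x_n<\tfrac14 .
\]
Hence $\zeta_k\to\zeta$ uniformly in $\Omega^k\cap B_{1/2}$, and $\zeta=q$ on the flat part of $\partial B_{1/2}^+$.

By linear theory, $\|\zeta\|_{C^3(B_{1/4}^+)}\leq C$. The second order Taylor polynomial $\zeta^{(2)}$ of $\zeta$ at $0$ therefore satisfies $A\cdot D^2\zeta^{(2)}=0$ and $|\zeta-\zeta^{(2)}|\leq C\lambda^3\leq\frac12\lambda^{5/2}$ in $B_\lambda^+$, for a small fixed $\lambda$. For a suitable $t_k=o(\eps_k)$, the polynomial
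\[
\tilde P_k=P_k+\eps_kr_k^2\,\zeta^{(2)}(\cdot/r_k)+t_k|x|^2
\]
is a solution. It satisfies \eqref{improve} for large $k$, and the claim is proved.

The condition $r\leq\eps^2$ is preserved when $(r,\eps)$ is replaced by $(\lambda r,\lambda^{1/2}\eps)$. So for small $\eps_0$ we can iterate the claim at each $\tilde y\in\partial\Omega\cap B_r(y)$. This gives quadratic solutions $P_{\tilde y}$ with $|D^2P_{\tilde y}|\leq K+1$ and
\[
|u(x)-P_{\tilde y}(x)|\leq C\eps_0r^{-1/2}|x-\tilde y|^{5/2}\quad\text{in }\Omega\cap B_r(\tilde y).
\]
For $x\in\Omega\cap B_{r/4}(y)$, apply Lemma \ref{savin} to $u$ and $P_{\hat x}$ in $B_{d(x)}(x)$. We obtain $|D^3u(x)|\leq C\eps_0(rd(x))^{-1/2}$, and it remains to take $C\eps_0\leq1$.
\end{proof}

\subsection{Blow-up sequences}

Let $y_k\in\partial\Omega$ and $r_k\to0^+$. Use adapted coordinates at $y_k$, and let $Q_k$ be the second order Taylor polynomial of $\varphi+g(y_k)d$ at $y_k$. Put $M_k=D^2Q_k=D^2\varphi(y_k)-g(y_k)\Pi(y_k)$. On $\Omega^k=r_k^{-1}\Omega$ define
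\[
z_k(x)=r_k^{-2}(u-Q_k)(r_kx),\qquad v_k(x)=z_k(x)+\tfrac12M_k[x].
\]
Then $v_k$ is a solution. Near $\partial\Omega$ we extend $g$ by $g(x)=g(\hat x)$, and we put
\[
g_k(x')=\frac{g(r_kx',0)-g(y_k)}{r_k}.
\]
After passing to a subsequence, $M_k\to M$ and $g_k\to\bar g$ locally uniformly, where $\bar g$ is Lipschitz on $\RR^{n-1}$ and $\bar g(0)=0$. We then call $(y_k,r_k)$ a \emph{blow-up sequence with trace} $\bar g$. By Lemma \ref{normal},
\begin{equation}\label{Mwindow}
|F(M')-\Theta|\leq\frac\pi2-c_0 .
\end{equation}

Enlarge $L$ so that it bounds the Lipschitz constant of every trace. From now on $e$ denotes a unit vector orthogonal to $e_n$. Enlarging $L$ once more, we have, uniformly on bounded subsets of $\overline{\Omega^k}$,
\begin{align}
|z_k-x_n\bar g(x')|&\leq Lx_n^2+o(1),\label{z0}\\
|\partial_ez_k|&\leq Lx_n+o(1)\quad\text{at interior points of differentiability.}\label{z1}
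\end{align}
Indeed, \eqref{z0} follows from \eqref{expand}. For \eqref{z1}, we use \eqref{tang}, Corollary \ref{gradcont} and $|e\cdot\nu(\hat x)|\leq C|x|$. Before rescaling, they give
\[
|\partial_e(w-g(y_k)d)|\leq|Dw\cdot\nu(\hat x)-g(y_k)|\,|e\cdot\nu(\hat x)|+Cd\leq C|x|^{3/2}+Cx_n .
\]

We do not assume that the $z_k$ are equicontinuous in $x_n$, and we work with the sequence itself. Let $H=\{x_n>0\}$. For $x\in H$, let $\sigma_e(x)$ be the largest limit of $\partial_ez_k(x_k)/x_n$ along subsequences, where $x_k\to x$ and $z_k$ is differentiable at $x_k$. By \eqref{z1}, $|\sigma_e|\leq L$. If $\sigma_e\leq a$ in $H$, then $\partial_ez_k\leq ax_n+o(1)$ almost everywhere, uniformly on compact subsets of $H$.

\begin{lemma}\label{drop}
Let $C_0=4L+1$. For each $T>0$ there is $\theta_T>0$ with the following property. Suppose that $\sigma_e\leq a$ in $H$, where $|a|\leq L$, and let $x=(x',h)\in H$. If
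\[
\bar g(x'+The)-\bar g(x')\leq(aT-C_0)h\quad\text{or}\quad\bar g(x')-\bar g(x'-The)\leq(aT-C_0)h,
\]
then $\sigma_e(x)\leq a-\theta_T$.
\end{lemma}

\begin{proof}
Assume the first inequality, and let $x_k\to x$ be points of differentiability of $z_k$. There are $\eps_k\to0^+$ such that
\[
\tilde z_k(\tilde x):=z_k(\tilde x)-(a\tilde x_n+\eps_k)\,e\cdot\tilde x
\]
is nonincreasing in the direction $e$ on the tube $\bar B_{h/4}(x_k)+[-Th,Th]e$. For large $k$ and $\tilde x\in\bar B_{h/4}(x_k)$ we have $|\tilde x-x|\leq h/2$. So \eqref{z0} gives
\begin{align*}
\tilde z_k(\tilde x+The)-\tilde z_k(\tilde x)
&\leq\tilde x_n\big(\bar g(\tilde x'+The)-\bar g(\tilde x')-aTh\big)+2L\tilde x_n^2+o(1)\\
&\leq\tilde x_n(-C_0h+Lh+3Lh)+o(1)\leq-\frac{h^2}4 .
\end{align*}
Moreover, $v_k-\tilde z_k$ is a quadratic polynomial whose Hessian has norm at most $C$. We rescale $B_{h/4}(x_k)$ to $B_1$ and apply Lemma \ref{line} with parameters $4T$, $\Lambda=C$ and $\eta=4$. This yields $\partial_e\tilde z_k(x_k)\leq-\theta h/4$. Hence $\sigma_e(x)\leq a-\theta/4$, where $\theta$ does not depend on $x$ or $a$.

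For the second inequality, apply Lemma \ref{line} in the same way to $-v_k$ and $-\tilde z_k$, in the direction $-e$.
\end{proof}

\begin{corollary}\label{trace}
If $\partial_e\bar g\leq b$ almost everywhere in $\RR^{n-1}$, then $\sigma_e\leq b$ in $H$.
\end{corollary}

\begin{proof}
Let $a=\sup_H\sigma_e$. If $a>b$, then Lemma \ref{drop} applies at every point of $H$ with $T=C_0/(a-b)$. This gives $a\leq a-\theta_T$, a contradiction.
\end{proof}

The next lemma uses the window condition \eqref{Mwindow} a second time.

\begin{lemma}\label{flat}
If the trace $\bar g$ is linear, then $\varrho(y_k)/r_k\to\infty$.
\end{lemma}

\begin{proof}
Write $\bar g(x')=p\cdot x'$. Corollary \ref{trace}, applied to $\pm e$ for each $e$ in a basis of $\RR^{n-1}$, shows that
\begin{equation}\label{horiz}
D_{x'}z_k-x_np\to0\quad\text{in }L^\infty_{\rm loc}(H).
\end{equation}
For $s\in\RR$ put
\[
P_s(x)=\tfrac12M[x]+x_n\,p\cdot x'+sx_n^2 .
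\]
By \eqref{F2} and \eqref{Mwindow}, there is a unique $s_*$ for which $P_{s_*}$ is a solution. We claim that $v_k\to P_{s_*}$ uniformly on bounded subsets of $\Omega^k$.

If not, then by \eqref{z0} and \eqref{horiz} there are a subsequence, heights $h_k\to h>0$ and $s\neq s_*$ such that $v_k=P_s+o(1)$ on bounded subsets of $\{x_n=h_k\}$. Suppose that $s>s_*$; the other case is symmetric. Fix $\tilde s\in(s_*,s)$. For small $\delta>0$ the polynomial
\[
U=P_{\tilde s}+(s-\tilde s)hx_n-\delta|x'|^2
\]
is a subsolution. Let $D_k=\Omega^k\cap\{|x'|<R,\ x_n<h_k\}$. We have $U\leq v_k+o(1)$ on the top of $D_k$, by the choice of $h_k$. By \eqref{z0}, the same holds on the bottom, and also on the side if $R$ is large and fixed. So it holds in $D_k$. For fixed $t\in(0,h)$ we deduce that
\[
\tilde st^2+(s-\tilde s)ht\leq z_k(0,t)+o(1)\leq Lt^2+o(1).
\]
This is impossible for small $t$, and the claim follows.

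Now fix any $R>0$. After undoing the rescaling, the claim shows that Lemma \ref{small} applies at $y_k$, with $r=Rr_k$ and $K=|D^2P_{s_*}|$, for all large $k$. Hence $\varrho(y_k)\geq Rr_k/4$ for large $k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm}}

\begin{lemma}\label{positive}
We have $\varrho(y)>0$ for every $y\in\partial\Omega$.
\end{lemma}

\begin{proof}
If $g|_{\partial\Omega}$ is differentiable at $y$, then a blow-up sequence with $y_k\equiv y$ has linear trace. So $\varrho(y)>0$ by Lemma \ref{flat}.

Suppose that $\varrho(y_0)=0$. The definition of $\varrho$ then gives $\varrho(y)\leq|y-y_0|$ for all $y\in\partial\Omega$. Let
\[
a=\lim_{r\to0}\ \operatorname*{ess\,sup}_{\partial\Omega\cap B_r(y_0)}|\nabla g| ,
\]
and choose points $y_k\to y_0$ at which $g$ is differentiable and $|\nabla g(y_k)|\to a$. Put $r_k=\varrho(y_k)$. Then $r_k>0$ and $r_k\to0$. After passing to a subsequence, $(y_k,r_k)$ is a blow-up sequence, and its trace $\bar g$ has Lipschitz constant at most $a$. We will show that $\bar g$ is linear. This contradicts Lemma \ref{flat}, because $\varrho(y_k)/r_k=1$.

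By the choice of $r_k$, we have $|D^3v_k|\leq\operatorname{dist}(\cdot,\partial\Omega^k)^{-1/2}$ in $\Omega^k\cap B_1$. Together with \eqref{z0}, this bounds $z_k$ in $C^{2,1/2}(\overline{\Omega^k\cap B_{1/2}})$. After extending these functions to $B_{1/2}$, we may assume that $z_k\to z$ in $C^2$. By \eqref{z0}, $z=0$ on $\{x_n=0\}$. The function $v=z+\frac12M[x]$ is a classical solution in $B_{1/2}^+$, and so is smooth there.

Since $Dw=g\nu$ on $\partial\Omega$ and $\Pi\nu=0$, we have
\[
\partial_e\partial_nz_k(0)=\partial_e\partial_nw(y_k)=\nabla g(y_k)\cdot e
\]
for every $e\perp e_n$. We may therefore choose $e$ with $\partial_e\partial_nz(0)=a$. By Corollary \ref{trace}, $\sigma_e\leq a$ in $H$. Thus
\[
Z:=ax_n-\partial_ez\geq0\quad\text{in }B_{1/2}^+,\qquad Z(0)=\partial_nZ(0)=0 .
\]
Moreover $DF(D^2v)\cdot D^2Z=0$, and this equation is uniformly elliptic because $D^2v$ is bounded. By the strong maximum principle and Hopf's lemma, $Z\equiv0$. Hence
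\[
\sigma_e(0,h)=a\quad\text{for }0<h<\tfrac12 .
\]

It follows that both inequalities in Lemma \ref{drop} fail at $(0,h)$, for every $T>0$. Taking $T=t/h$, we find
\[
\bar g(te)\geq at-C_0h,\qquad \bar g(-te)\leq-at+C_0h\qquad\text{for }t>0 .
\]
Let $h\to0$. Since $\bar g$ is $a$-Lipschitz, we get $\bar g(te)=at$ for all $t\in\RR$.

Finally, a Lipschitz function with a full line of maximal slope is affine, as in Crandall and Evans \cite{CE}. Indeed, for each $x'$ and $t>0$,
\[
at-a|x'-te|\leq\bar g(x')\leq-at+a|x'+te| ,
\]
and both bounds tend to $a\,e\cdot x'$ as $t\to\infty$. So $\bar g$ is linear, which is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
We first show that $\varrho$ has a positive lower bound which depends only on $\Omega$, $\Theta$ and an upper bound for $\|\varphi\|_{C^5}$. Otherwise there are data $\varphi_j$ bounded in $C^5$, with solutions $u_j$, and points $y_j\in\partial\Omega$ at which the regularity scale of $u_j$ tends to zero. We may assume that $y_j\to y$ and $\varphi_j\to\varphi$ in $C^4$. By Lemma \ref{comp}, $u_j$ converges uniformly to the solution $u$ with data $\varphi$.

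By Lemma \ref{positive}, $u$ is $C^{2,1/2}$ up to the boundary near $y$. Its second order Taylor polynomial $P$ at $y$ is a quadratic solution. Let $\eps_0$ be given by Lemma \ref{small} for $K=|D^2P|$; it can be chosen independent of $j$. Fix $r\leq\eps_0^2$ such that $|u-P|\leq\frac12\eps_0r^2$ in $\Omega\cap B_{3r}(y)$. For large $j$, Lemma \ref{small} applies to $u_j$ at $y_j$. So the regularity scale of $u_j$ at $y_j$ is at least $r/4$, a contradiction.

The lower bound for $\varrho$ and the Lipschitz bound for $u$ give $\|u\|_{C^{2,1/2}(\overline{\Omega_{2\delta}})}\leq C$, with $\delta$ and $C$ as stated. The equation is then uniformly elliptic along $u$ in $\Omega_{2\delta}$. Since $\varphi$ is smooth, Schauder theory gives $u\in C^\infty(\overline{\Omega_\delta})$.
\end{proof}

\section{Existence of a non-smooth solution}\label{Sec5}

\begin{proof}[Proof of Example \ref{Ex1}]
Since $\Theta<\frac{(n-2)\pi}2$, we can choose $A>0$ with $(n-1)\arctan A\geq\Theta+\frac\pi2$. Let
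\[
\varphi=\Big(\frac A2+1\Big)|x'|^2 .
\]
Each supporting hyperplane of $\Omega$ meets $\bar\Omega$ in a single point $y$. So for each $\eps>0$ and large $K$, the quadratic solutions
\[
\varphi(y)+\tfrac12\tan(\Theta/n)|x-y|^2\pm\big(\eps+K\nu(y)\cdot(x-y)\big)
\]
bound $\varphi$ from above and below on $\partial\Omega$. With these barriers and Lemma \ref{comp}, Perron's method \cite[Section 4]{CIL} gives a unique solution $u\in C^0(\bar\Omega)$ of \eqref{eqn}.

For $K\geq1$ let
\[
U_K=\frac A2|x'|^2+Kx_n-K^3x_n^2 .
\]
Then $F(D^2U_K)>(n-1)\arctan A-\frac\pi2\geq\Theta$, so $U_K$ is a subsolution. We check that $U_K\leq\varphi$ on $\partial\Omega$. If $x_n\geq K^{-2}$, then $Kx_n-K^3x_n^2\leq0$. If $x_n<K^{-2}$, then $|x'|^4=x_n(2-x_n)\geq x_n$, and so $Kx_n\leq\sqrt{x_n}\leq|x'|^2$.

Hence $u\geq U_K$ in $\Omega$, while $u(0,0)=0$. For $0<t\leq\frac14$ we take $K=1/(2\sqrt t)$ and obtain
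\[
u(0,t)\geq Kt-K^3t^2=\tfrac38\sqrt t .\qedhere
\]
\end{proof}

\end{document}
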